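\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\E}{\mathcal{E}}
\newcommand{\MSpin}{\mathrm{MSpin}}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\secat}{secat}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title[The category of a blow-up]{The Lusternik--Schnirelmann category of a projective blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 55M30, 14F45, Secondary 14E05, 55Q55, 57R65.}
\keywords{Lusternik--Schnirelmann category, birational morphism, Thom spectrum, topological complexity}

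\begin{abstract}
Let $n\geq 3$. We construct a smooth complex projective variety of dimension $n$ whose Lusternik--Schnirelmann category is $2n-1$, and whose blow-up along a smooth subvariety of codimension two has category $n+1$. It follows that Rudyak's inequality holds for all birational morphisms of smooth projective $n$-folds if and only if $n\leq 2$. The same varieties show that a birational morphism can raise topological complexity, and each of its higher analogues, by an arbitrarily large amount.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, connected, complex projective variety of complex dimension $n$. Its \emph{Lusternik--Schnirelmann category} $\cat X$ is the least $k$ such that $X$ is covered by $k+1$ open sets, each contractible in $X$. The powers of a K\"ahler class and the dimension of $X$ give
\begin{equation}
  \label{range}
  n\leq\cat X\leq 2n,
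\end{equation}
and $\cat X=n$ if $X$ is simply-connected. The blow-up of $X$ along a smooth subvariety has the same fundamental group as $X$, and its cohomology ring contains that of $X$. One might therefore expect that blowing up cannot lower the category. We show that it can lower it across almost the whole of the range~(\ref{range}).

\begin{thm}
  \label{main}
  For each $n\geq 3$ there is a smooth complex projective variety $X$ of dimension~$n$ and a smooth subvariety $Z\subset X$ of codimension two such that the blow-up $\widehat{X}$ of $X$ along~$Z$ satisfies
  \[\cat\widehat{X}=n+1,\qquad\mbox{while}\qquad\cat X=2n-1.\]
  The variety $X$ is Spin, its canonical bundle is ample, and its fundamental group is finite abelian.
\end{thm}

Theorem~\ref{main} is deduced from Theorem~\ref{general}, which also treats Farber's topological complexity $\TC=\TC_{2}$~\cite{Fa} and its higher analogues $\TC_{s}$~\cite{Ru10}. For the same varieties it gives
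\[\TC_{s}(X)-\TC_{s}(\widehat{X})\geq n-s-1.\]

The problem goes back to Rudyak~\cite{Ru99}, who conjectured that $\cat M\geq\cat N$ whenever there is a degree one map $M\to N$ of closed oriented manifolds. He proved this inequality for stably parallelizable manifolds in a range of dimensions, and for all manifolds of real dimension at most four~\cite{Ru17}. Dranishnikov and Scott~\cite{DSc} proved it for normal maps when $N$ is $(r-1)$-connected and $\dim N\leq 2r\cat N-3$. Dranishnikov and Kundu~\cite{DK} proved it for simply-connected Spin manifolds of dimension at most eight. They single out birational morphisms of smooth projective varieties as perhaps the most interesting case, and note that the blow-up of a point is covered by the connected sum formula of Dranishnikov and Sadykov~\cite{DSa}. The corresponding question for $\TC_{s}$ was taken up by Rudyak and Sarkar~\cite{RS} and by Scott~\cite{Sc}, who gave conditions under which the inequality holds. Since a birational morphism has degree one, Theorem~\ref{main} contradicts the general conjecture too. Our concern, however, is the algebraic problem, in which neither the manifolds nor the map may be altered by surgery.

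The argument has a parallel in work of So and Theriault~\cite{ST}. They decompose the suspension of a closed orientable $4$-manifold with no $2$-torsion in its homology, and read off its generalized cohomology from the result. Apart from homology, all that matters is whether the manifold is Spin. If it is then the top cell splits off. If it is not then the top cell lies in a summand $\Sigma\CP^{2}$, which absorbs every occurrence of the Hopf map $\eta$ in the attaching map. A blow-up in codimension two replaces each normal $4$-disc by a punctured $\overline{\CP}{}^{2}$, so fibrewise it passes from the first case to the second. A similar dichotomy appears here in Spanier--Whitehead dual form, for Thom spectra. On the Spin variety $X$ a multiple of $\eta$ survives and detects a long product in stable cohomotopy. Blowing up smashes the relevant Thom spectrum with $\Sigma^{-2}\CP^{2}$, and this multiple of $\eta$ disappears. A similar role is played by $\eta$ in work on macroscopic dimension by Bolotov~\cite{Bo} and by Bolotov and Dranishnikov~\cite{BD}, and in Dranishnikov's study of Spin manifolds $M$ with $\cat M=\dim M-1$~\cite{Dr}.

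The main work is to find a projective variety whose category is large only because of $\eta$. We begin with a product of elliptic curves and realize it as the zero locus of a vector bundle on a variety with finite fundamental group. We then twist the bundle by a highly divisible power of an ample line bundle. The twist replaces the fundamental group of the zero locus by a finite group, but changes its bordism class only by a highly divisible element. The bordism class is then shown to control the category. Consequences for birational morphisms, topological complexity and cup length are given in Section~\ref{sec:apps}.

\section{Preliminary information on zero loci}
\label{sec:prelim}

This section describes the bordism class of a zero locus and how it changes when the bundle is twisted. A map is \emph{$k$-connected} if it induces an isomorphism on $\pi_{i}$ for $i<k$ and an epimorphism on $\pi_{k}$. The hyperplane bundle on a projective space is written $H$, the canonical bundle of $Y$ is written $\omega_{Y}$, and external sums and tensor products are written $\boxplus$ and $\boxtimes$.

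Let $Y$ be a compact, connected complex manifold with tangent bundle $T$, let $V$ be a complex vector bundle on $Y$, and suppose that
\[n=\dim_{\C}Y-\rank_{\C}V\geq 0.\]
For a map $K\to Y$, let $K^{V-T}$ be the Thom spectrum of the pullback of the virtual bundle $V-T$. Its bottom cells are in dimension $-2n$. Put
\[\Omega(Y,V)=\pi_{0}(Y^{V-T}).\]
By the Pontryagin--Thom construction this is the bordism group of \emph{normal maps}, that is, of maps $f\colon M\to Y$ from closed smooth $2n$-manifolds together with a stable isomorphism of real bundles $TM\oplus f^{\ast}V\cong f^{\ast}T$. An element is \emph{supported on $K$} if it is in the image of $\pi_{0}(K^{V-T})$. We say that it \emph{lifts} if it is supported on the universal cover $\widetilde{Y}$.

Let $e(V)\in\Omega(Y,V)$ be the composite
\[S^{0}\longrightarrow Y^{-T}\longrightarrow Y^{V-T}\]
of the Pontryagin--Thom collapse and the zero section of $V$. It is the bordism class of the zero locus of any section of $V$ that is transverse to zero. The smash product gives a pairing
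\[\Omega(Y,V)\otimes\Omega(Y',V')\longrightarrow\Omega(Y\times Y',V\boxplus V')\]
for which $e(V)\wedge e(V')=e(V\boxplus V')$. A product of elements that lift also lifts.

\begin{lemma}
  \label{finiteindex}
  If $\pi_{1}(Y)$ is finite then the elements that lift form a subgroup of finite index in $\Omega(Y,V)$.
\end{lemma}

\begin{proof}
The group $\Omega(Y,V)$ is finitely generated. By the Thom isomorphism, the rationalization of $\pi_{0}(\widetilde{Y}^{V-T})\to\pi_{0}(Y^{V-T})$ is $H_{2n}(\widetilde{Y};\Q)\to H_{2n}(Y;\Q)$. The transfer shows that this is onto.
\end{proof}

The next lemma shows where $\eta$ enters and how $\CP^{2}$ removes it.

\begin{lemma}
  \label{eta}
  The following hold:
  \begin{itemize}
    \item[(a)] if $n=1$ and $z\in\Omega(Y,V)$ has trivial image in $H_{2}(Y;\Z)$, then $z=\eta y$ for some $y\in\pi_{-1}(Y^{V-T})$;
    \item[(b)] $(\CP^{1})^{H-T}\simeq\Sigma^{-2}\CP^{2}$, and $e(H)\in\Omega(\CP^{1},H)$ satisfies $\eta\,e(H)=0$.
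  \end{itemize}
\end{lemma}

\begin{proof}
For (a), replace $Y$ by a $CW$-complex with one $0$-cell and let $Y_{1}$ be its $1$-skeleton. As $V-T$ is orientable it is trivial over $Y_{1}$, so
\[Y_{1}^{V-T}\simeq S^{-2}\vee\bigvee S^{-1}.\]
The Hurewicz and Thom isomorphisms give $\pi_{0}(Y^{V-T},Y_{1}^{V-T})\cong H_{2}(Y,Y_{1};\Z)$. Hence $z$ is supported on $Y_{1}$. The group $\pi_{0}$ of the wedge is generated by $\eta^{2}$ on $S^{-2}$ and by $\eta$ on each~$S^{-1}$, so $z$ is a multiple of $\eta$.

For (b), the virtual bundle $H-T$ has rank zero and odd first Chern class. So $Sq^{2}$ is nonzero on its Thom class, and its Thom spectrum is $S^{0}\cup_{\eta}e^{2}\simeq\Sigma^{-2}\CP^{2}$. This spectrum has $\pi_{1}=0$.
\end{proof}

For $a\geq 1$, let $\psi_{a}\colon\CP^{D}\to\CP^{D}$ raise each homogeneous coordinate to the $a^{th}$ power. It preserves the skeleta $\CP^{i}$, including the basepoint $\CP^{0}$, and it has degree $a^{i}$ on $\CP^{i}$. Also, $\psi_{a}\psi_{b}=\psi_{ab}$ and $\psi_{a}^{\ast}H\cong H^{a}$.

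\begin{lemma}
  \label{power}
  Let $F$ be a contravariant homotopy functor from finite pointed $CW$-complexes to abelian groups that takes cofibrations to exact sequences. If $q^{D}$ divides $a$ then
  \[\psi_{a}^{\ast}F(\CP^{D})\subseteq qF(\CP^{D}).\]
\end{lemma}

\begin{proof}
Let $F_{i}$ be the kernel of $F(\CP^{D})\to F(\CP^{i-1})$, so $F_{1}=F(\CP^{D})$ and $F_{D+1}=0$. If $u\in F_{i}$ then the restriction of $u$ to $\CP^{i}$ comes from $F(S^{2i})$, on which $\psi_{q}$ induces multiplication by $q^{i}$. Thus $\psi_{q}^{\ast}u-q^{i}u\in F_{i+1}$. It follows that $\psi_{q}^{\ast}$ maps $F_{i}+qF_{1}$ into $F_{i+1}+qF_{1}$. Applying this $D$ times gives $(\psi_{q}^{\ast})^{D}F_{1}\subseteq qF_{1}$, and the lemma follows.
\end{proof}

Let $BF$ be the classifying space for stable spherical fibrations. Its homotopy groups are finite, so $[K,BF]$ is a finite abelian group for any finite complex $K$ (see~\cite{At}). A stable fibre homotopy equivalence $\theta$ from the sphere bundle of $V'$ to that of $V$ induces equivalences $K^{V'-T}\to K^{V-T}$ which are natural in $K\to Y$. It therefore induces an isomorphism $\theta_{\ast}\colon\Omega(Y,V')\to\Omega(Y,V)$, and $z$ is supported on $K$ if and only if $\theta_{\ast}z$ is.

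\begin{prop}
  \label{twist}
  Let $L$ be a complex line bundle on $Y$ and let $q\geq 1$. There is an integer $a_{0}\geq 1$ with the following property. For every positive multiple $a$ of $a_{0}$ there is a stable fibre homotopy equivalence $\theta$ from $V\otimes L^{a}$ to $V$ such that
  \[\theta_{\ast}e(V\otimes L^{a})-e(V)\in q\,\Omega(Y,V).\]
\end{prop}

\begin{proof}
Choose a map $\varphi\colon Y\to P=\CP^{D}$ with $\varphi^{\ast}H\cong L$. The class of $V\boxtimes H-V\boxtimes\C$ in $[Y\times P,BF]$ vanishes on $Y\times\ast$, so it comes from the finite group $[Y_{+}\wedge P,BF]$. By Lemma~\ref{power} it is annihilated by $(1\times\psi_{a_{1}})^{\ast}$ for some $a_{1}\geq 1$. Hence there is a stable fibre homotopy equivalence $\Theta$ from $V\boxtimes H^{a_{1}}$ to $V\boxtimes\C$ over $Y\times P$. Its restriction to $Y\times\ast$ is a self-equivalence of $V$. Composing with the pullback of an inverse, we may assume that this restriction is homotopic to the identity.

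Continue to write $T$ for the pullback of the tangent bundle of $Y$, and consider the composite
\[\epsilon\colon Y^{-T}\wedge P_{+}=(Y\times P)^{-T}\longrightarrow(Y\times P)^{V\boxtimes H^{a_{1}}-T}\stackrel{\Theta}{\longrightarrow}(Y\times P)^{V-T}\longrightarrow Y^{V-T},\]
where the first map is the zero section and the last is the projection. Let $\epsilon_{0}$ be the projection $Y^{-T}\wedge P_{+}\to Y^{-T}$ followed by the zero section of $V$. Then $\epsilon$ and $\epsilon_{0}$ agree over $Y\times\ast$, so $\epsilon-\epsilon_{0}$ comes from $F(P)$, where $F(K)=[Y^{-T}\wedge K,Y^{V-T}]$.

Put $a_{0}=a_{1}q^{D}$ and write $a=a_{1}a_{2}$, so $q^{D}$ divides $a_{2}$. Since $\epsilon_{0}\circ(1\wedge\psi_{a_{2}})=\epsilon_{0}$, Lemma~\ref{power} shows that
\begin{equation}
  \label{divisible}
  \epsilon\circ(1\wedge\psi_{a_{2}})-\epsilon_{0}\quad\mbox{is divisible by $q$.}
\end{equation}
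Let $\theta$ be the pullback of $\Theta$ along $(1,\psi_{a_{2}}\varphi)\colon Y\to Y\times P$. This is an equivalence from $V\otimes L^{a}$ to $V$. Let $\delta\colon S^{0}\to Y^{-T}\to Y^{-T}\wedge P_{+}$ be the collapse followed by the map induced by $(1,\varphi)$. The naturality of the zero section gives
\[\theta_{\ast}e(V\otimes L^{a})=\epsilon\circ(1\wedge\psi_{a_{2}})\circ\delta\qquad\mbox{and}\qquad e(V)=\epsilon_{0}\circ\delta.\]
The proposition now follows from~(\ref{divisible}).
\end{proof}

The use of highly divisible degrees to suppress torsion in normal bordism is familiar from the work of Kreck and Traving on complete intersections~\cite{Kr}.

We also need the Lefschetz theorem for zero loci. More general versions are in~\cite{La,Ok}. The case below follows from the Morse theoretic argument of Bott and Griffiths, which we recall.

\begin{lemma}
  \label{lefschetz}
  Let $Y$ be projective and let $V$ be the tensor product of a globally generated holomorphic bundle and an ample line bundle. If $X$ is the zero locus of a holomorphic section~$s$ of $V$ that is transverse to zero, then the inclusion $X\to Y$ is $n$-connected.
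\end{lemma}

\begin{proof}
The bundle $V$ has a hermitian metric whose curvature $\mathcal{R}$ is Griffiths positive. At a point of $Y-X$, the tangent vectors $v$ with $\nabla_{v}s\in\C s$ form a complex subspace of dimension at least $n+1$. On this subspace the Levi form of $\log|s|^{2}$ equals $-\langle\mathcal{R}(v,\bar{v})s,s\rangle/|s|^{2}$, so it is negative definite. By transversality, $\log|s|^{2}$ has no critical points near $X$, and its low sublevel sets together with $X$ are tubular neighbourhoods of $X$. After a small compactly supported perturbation it is a Morse function whose Levi form still has at least $n+1$ negative eigenvalues everywhere. Each critical point then has index at least $n+1$. Thus, up to homotopy, $Y$ is obtained from $X$ by attaching cells of dimension at least $n+1$.
\end{proof}

\section{A bordism test for small category}
\label{sec:small}

The goal of this section is Proposition~\ref{smalltest}, which bounds the category of a manifold from above in terms of its bordism class.

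For a connected $CW$-complex $Y$, let $G_{k}(Y)\to Y$ be the $k^{th}$ Ganea fibration. It is the fibrewise join of $k+1$ copies of the path fibration, and its fibre is the $(k+1)$-fold join $\ast^{k+1}\Omega Y$, which is $(k-1)$-connected. It has a section if and only if $\cat Y\leq k$. By naturality, a map into $Y$ that factors up to homotopy through a complex of category at most $k$ has a lift to $G_{k}(Y)$. A simply-connected complex of dimension at most $2n$ has category at most $n$. These facts can be found in~\cite{CLOT}.

The first lemma is a standard comparison of Ganea fibrations; see~\cite{DKR} for the argument.

\begin{lemma}
  \label{compare}
  Let $f\colon M\to Y$ be a $c$-connected map of connected $CW$-complexes, and let $c,k\geq 2$. If $f$ has a lift to $G_{k}(Y)$ and $\dim M\leq c+k-1$, then $\cat M\leq k$.
\end{lemma}

\begin{proof}
The map $\ast^{k+1}\Omega f$ is a composite of maps of the form
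\[\Omega f\ast 1\colon\Omega M\ast C\longrightarrow\Omega Y\ast C,\]
where $C$ is a join of $k$ nonempty spaces and so is $(k-2)$-connected. The cofibre of $\Omega f\ast 1$ is $\Sigma Q\wedge C$, where $Q$ is the cofibre of $\Omega f$. As $\Omega f$ is $(c-1)$-connected, the reduced homology of $Q$ vanishes below degree $c$, and so that of $\Sigma Q\wedge C$ vanishes below degree $c+k$. The joins are simply-connected, so $\ast^{k+1}\Omega f$ is $(c+k-1)$-connected. Therefore the map $G_{k}(M)\to f^{\ast}G_{k}(Y)$ is $(c+k-1)$-connected. The lift of $f$ is a section of $f^{\ast}G_{k}(Y)$, and the bound on $\dim M$ implies that it factors up to homotopy through $G_{k}(M)$. Hence $G_{k}(M)\to M$ has a section.
\end{proof}

We return to the notation $Y$, $V$ and $n$ of Section~\ref{sec:prelim}.

\begin{prop}
  \label{smalltest}
  Let $n\geq 2$ and let $f\colon M\to Y$ be a normal map from a closed $2n$-manifold. If
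  \begin{itemize}
    \item $f$ is $n$-connected, and
    \item the class of $f$ in $\Omega(Y,V)$ lifts,
  \end{itemize}
  then $\cat M\leq n+1$.
\end{prop}

\begin{proof}
By hypothesis there is a normal bordism $g\colon W\to Y$ from $f$ to a map $f_{0}\colon M_{0}\to Y$ that factors through $\widetilde{Y}$. A normal map from a compact manifold of dimension at least $2n$ to a finite complex can be made $n$-connected by surgeries in the interior~\cite[Theorem 1.2]{Wa}. So we may assume that $g$ is $n$-connected. Then $M\to W$ induces an isomorphism on $\pi_{i}$ for $i\leq n-1$. Hence $H_{i}(W,M;\mathcal{M})=0$ for $i\leq n-1$ and any local coefficient system $\mathcal{M}$. As $W$ is orientable of dimension $2n+1$, Poincar\'e--Lefschetz duality gives
\begin{equation}
  \label{vanishing}
  H^{i}(W,M_{0};\mathcal{M})\cong H_{2n+1-i}(W,M;\mathcal{M})=0\qquad\mbox{for $i\geq n+2$.}
\end{equation}

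The map $f_{0}$ factors up to homotopy through the $2n$-skeleton of $\widetilde{Y}$, which has category at most $n$. So $f_{0}$ has a lift to $G_{n+1}(Y)$. The obstructions to extending this to a lift of $g$ lie in the groups
\[H^{i}(W,M_{0};\pi_{i-1}(\ast^{n+2}\Omega Y)).\]
These vanish for $i\leq n+1$ because $\ast^{n+2}\Omega Y$ is $n$-connected, and for $i\geq n+2$ by~(\ref{vanishing}). Thus $g$, and therefore $f$, has a lift to $G_{n+1}(Y)$. Now apply Lemma~\ref{compare} with $c=n$ and $k=n+1$.
\end{proof}

The next lemma is the known case of Rudyak's inequality in which the target has maximal category.

\begin{lemma}
  \label{maximal}
  Let $f\colon M\to N$ be a degree one map of closed, connected, oriented $k$-manifolds, where $k\geq 3$. If $\cat M<k$ then $\cat N<k$.
\end{lemma}

\begin{proof}
The only obstruction to a section of $G_{k-1}(N)\to N$ is the primary one, which lies in $H^{k}(N;\pi_{k-1}(\ast^{k}\Omega N))$. Since $f$ has a lift to $G_{k-1}(N)$, this class is in the kernel of $f^{\ast}$. By Poincar\'e duality, a degree one map is injective on cohomology with local coefficients.
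\end{proof}

\section{A cohomotopy test for large category}
\label{sec:large}

We now turn to lower bounds. The \emph{sectional category} $\secat p$ of a map $p\colon B'\to B$ is the least $k$ such that $B$ is covered by $k+1$ open sets over each of which $p$ has a homotopy section. For a connected complex $X$, $\cat X$ is the sectional category of $\ast\to X$, and for $s\geq 2$, $\TC_{s}(X)$ is that of the diagonal $X\to X^{s}$. It is convenient to put $\TC_{1}(X)=\cat X$. The product inequality for category gives
\begin{equation}
  \label{TCupper}
  \TC_{s}(X)\leq\cat(X^{s})\leq s\cdot\cat X.
\end{equation}

Let $R=S^{0}\cup_{4}e^{1}$ be the mod-$4$ Moore spectrum and let $\iota\colon S^{0}\to R$ be the inclusion. Write $R^{k}(B)=[B_{+},\Sigma^{k}R]$ for mod-$4$ stable cohomotopy. Note that $R^{k}(\ast)=0$ for $k>0$. Let $\sigma\in R^{1}(S^{1})\cong\Z/4\Z$ be the generator given by $\iota$.

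The identity map of $R$ has order $4$~\cite{AT}, so $\iota\wedge 1\colon R\to R\wedge R$ has a left homotopy inverse. Iterating gives maps $\mu_{r}\colon R^{\wedge r}\to R$ with $\mu_{r}\circ\iota^{\wedge r}\simeq\iota$. Fix such maps, and for $u_{1},\ldots,u_{r}\in R^{1}(B)$ define
\[u_{1}\cdots u_{r}=\mu_{r}\circ(u_{1}\wedge\cdots\wedge u_{r})\circ\Delta\in R^{r}(B),\]
where $\Delta\colon B_{+}\to(B_{+})^{\wedge r}$ is the diagonal. This product is natural in $B$. Neither associativity nor commutativity will be needed. The following is the usual cup length estimate of Schwarz~\cite{Sch}. Stable cohomotopy was brought to bear on degree one maps by Rudyak~\cite{Ru99}.

\begin{lemma}
  \label{cuplength}
  Let $p\colon B'\to B$ be a map to a finite simplicial complex and let $u_{1},\ldots,u_{r}\in R^{1}(B)$. If $p^{\ast}u_{i}=0$ for each $i$ and $u_{1}\cdots u_{r}\neq 0$, then $\secat p\geq r$.
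\end{lemma}

\begin{proof}
If $\secat p<r$ then, after subdividing, $B$ is a union of subcomplexes $B_{1},\ldots,B_{r}$ over which $p$ has homotopy sections. Then $u_{i}$ vanishes on $B_{i}$ and so factors through $B/B_{i}$. The diagonal $B_{+}\to B/B_{1}\wedge\cdots\wedge B/B_{r}$ is constant, so $u_{1}\cdots u_{r}=0$.
\end{proof}

Next, we produce degree one classes on spaces with finite fundamental group.

\begin{lemma}
  \label{lens}
  There is an even integer $m\geq 2$, a loop $S^{1}\to\Lambda$ generating the fundamental group of the lens space $\Lambda=S^{7}/(\Z/m\Z)$, and a class $\lambda\in R^{1}(\Lambda)$ whose restriction to this loop is $\sigma$.
\end{lemma}

\begin{proof}
Since $[\CP^{3},BF]$ is finite, Lemma~\ref{power} gives $b\geq 1$ such that $H^{b}$ is stably fibre homotopy trivial over $\CP^{3}$. So $H^{b}$ has a Thom class in stable cohomotopy. Put $m=4^{3}b$. Pulling back along $\psi_{4^{3}}$ gives a Thom class $t$ for $H^{m}$, and by Lemma~\ref{power} the restriction of $t$ to the zero section is divisible by $4$.

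The circle bundle of $H^{m}$ is $\Lambda$, and a fibre generates $\pi_{1}(\Lambda)$. Let $D$ be the disc bundle and consider the exact sequence
\[R^{1}(\Lambda)\stackrel{\partial}{\longrightarrow}R^{2}(D,\Lambda)\longrightarrow R^{2}(D).\]
The class $\iota_{\ast}t$ maps to zero in $R^{2}(D)$, so $\iota_{\ast}t=\partial\lambda$ for some $\lambda$. On a fibre, $\partial\colon R^{1}(S^{1})\to R^{2}(D^{2},S^{1})$ is an isomorphism, so $\lambda$ restricts to $\pm\sigma$. Change the sign of $\lambda$ if necessary.
\end{proof}

For the test, let $Y$, $V$ and $n$ be as in Section~\ref{sec:prelim}, with $n\geq 1$. Assume that:
\begin{equation}
  \label{torushyp}
  \begin{split}
    \bullet & \ \mbox{$V$ is holomorphic and $\det V\cong\omega_{Y}^{-1}$;} \\
    \bullet & \ \mbox{$V$ has a transverse holomorphic section whose zero locus is a complex torus $A$.}
  \end{split}
\end{equation}
Let $K$ be a real torus of dimension $k\geq 0$ and put $r=2n+k-1$. Identify the Lie group $A\times K$ with $(S^{1})^{r+1}$, and let $p_{1},\ldots,p_{r}$ be all but one of the coordinate projections.

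\begin{prop}
  \label{largetest}
  Assume~(\ref{torushyp}). Let $X\subset Y$ be a closed submanifold and let $u_{1},\ldots,u_{r}\in R^{1}(Y\times K)$. If
  \begin{itemize}
    \item some element of $e(V)+4\,\Omega(Y,V)$ is supported on $X$, and
    \item $u_{i}$ restricts to $p_{i}^{\ast}\sigma$ on $A\times K$ for each $i$,
  \end{itemize}
  then the restriction of $u=u_{1}\cdots u_{r}$ to $X\times K$ is nonzero.
\end{prop}

\begin{proof}
A holomorphic trivialization of $\det V\otimes\omega_{Y}$ gives an $SU$-structure, and hence a Spin structure, on $V-T$. Let $\tau\colon Y^{V-T}\to\Sigma^{-2n}\MSpin$ be the Thom class. Let $\kappa\colon S^{k}\to K_{+}$ be the stable map given by the invariant framing of $K$. For $z\in\Omega(Y,V)$ let $\Phi(z)$ be the composite
\[S^{k}\xrightarrow{z\wedge\kappa}Y^{V-T}\wedge K_{+}\longrightarrow Y^{V-T}\wedge(Y\times K)_{+}\xrightarrow{\tau\wedge u}\Sigma^{k-1}\MSpin\wedge R,\]
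where the middle map is given by the Thom diagonal. This defines a homomorphism
\[\Phi\colon\Omega(Y,V)\longrightarrow\pi_{1}(\MSpin\wedge R),\]
and the target is annihilated by $4$. If $u$ vanishes on $X\times K$ then $\Phi$ vanishes on every element supported on $X$, and the first hypothesis gives $\Phi(e(V))=0$. So it suffices to show that $\Phi(e(V))\neq 0$.

The class $e(V)$ is represented by $A$. The normal bundle of $A$ is holomorphically isomorphic to $V|_{A}$, so the induced Spin structure on $A$ is determined by a holomorphic trivialization of~$\omega_{A}$. Such a trivialization is translation invariant. Therefore the Spin structure on $A\times K$ is the one given by an invariant framing.

Since $\mu_{r}\circ\iota^{\wedge r}\simeq\iota$, the restriction of $u$ to $A\times K$ is $\iota_{\ast}c$, where $c$ is the composite
\[A\times K\xrightarrow{(p_{1},\ldots,p_{r})}(S^{1})^{r}\longrightarrow(S^{1})^{\wedge r}=S^{r}.\]
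Hence $\Phi(e(V))$ is the image under $\iota_{\ast}\colon\pi_{1}(\MSpin)\to\pi_{1}(\MSpin\wedge R)$ of the Spin bordism class of a regular fibre of $c$. That fibre is a circle with its invariant framing, which represents the nonzero element $\eta$ of $\pi_{1}(\MSpin)\cong\Z/2\Z$. The kernel of $\iota_{\ast}$ is $4\,\pi_{1}(\MSpin)=0$, so $\Phi(e(V))\neq 0$.
\end{proof}

\section{The category of certain zero loci and their blow-ups}
\label{sec:construction}

In this section we construct varieties to which both tests apply. Let $m$ be as in Lemma~\ref{lens} and let $\Gamma=(\Z/m\Z)^{3}$. Fix an elliptic curve $E$ and identify it with $S^{1}\times S^{1}$ as a Lie group, so that $\pi_{1}(E)=\Z^{2}$.

The first step is a version of the Godeaux--Serre construction~\cite{Se} in which the variety is required to contain $E$.

\begin{lemma}
  \label{threefold}
  Let $\rho\colon\pi_{1}(E)\to\Gamma$ be a homomorphism and let $d\geq 3$. There is a smooth projective threefold $U$ containing $E$ such that:
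  \begin{itemize}
    \item[(a)] $\pi_{1}(U)\cong\Gamma$, and the inclusion of $E$ induces $\rho$;
    \item[(b)] if the image of $\rho$ is cyclic then $[E]\in H_{2}(U;\Z)$ is $d$ times a spherical class.
  \end{itemize}
\end{lemma}

\begin{proof}
Let $\widetilde{E}\to E$ be the principal $\Gamma$-cover determined by $\rho$; it need not be connected. Take a line bundle of degree $d$ on $E$. Its pullback to $\widetilde{E}$ is $\Gamma$-linearized, and it is very ample because its degree on each component is at least $3$. Its sections embed $\widetilde{E}$ equivariantly in the projective space of a linear representation of $\Gamma$. Add four copies of the regular representation. This gives an equivariant embedding $\widetilde{E}\subset\CP^{N}$ for which the set $\Sigma$ of points of $\CP^{N}$ with nontrivial stabilizer has codimension at least $4$. As $\Gamma$ acts freely on $\widetilde{E}$, this curve is disjoint from $\Sigma$.

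The quotient $Q=\CP^{N}/\Gamma$ is a projective variety which is smooth away from $\Sigma/\Gamma$, and it contains $E=\widetilde{E}/\Gamma$. Let $\mathcal{I}_{E}$ be the ideal sheaf of $E$ and choose an ample line bundle $\mathcal{A}$ on $Q$ such that $\mathcal{I}_{E}\otimes\mathcal{A}$ is globally generated. Let $U$ be the common zero locus of $N-3$ general sections of $\mathcal{A}$ that vanish on $E$.

These sections move in a linear system with no base points outside $E$. So $U$ misses $\Sigma/\Gamma$, which has dimension at most $N-4$, and by Bertini's Theorem $U$ is cut out transversely away from $E$. Along $E$, the differentials of the sections are $N-3$ general sections of the globally generated bundle $(\mathcal{I}_{E}/\mathcal{I}_{E}^{2})\otimes\mathcal{A}$ of rank $N-1$. Such sections are dependent only in codimension~$3$, so they are independent everywhere on the curve $E$. Thus $U$ is a smooth threefold.

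The preimage $\widetilde{U}\subset\CP^{N}$ of $U$ is a smooth complete intersection of dimension $3$ on which $\Gamma$ acts freely. By Lemma~\ref{lefschetz} its inclusion is $3$-connected. So $\widetilde{U}$ is the universal cover of $U$. This cover restricts to $\widetilde{E}$ over $E$, proving~(a).

Further, $\pi_{2}(U)\cong\pi_{2}(\CP^{N})\cong\Z$. The hyperplane bundle descends to a line bundle on $U$ which has degree $1$ on a generator $\alpha$ of $\pi_{2}(U)$ and degree $d$ on $E$. If the image of $\rho$ is cyclic then $[E]$ maps to zero in $H_{2}(\Gamma;\Z)$, because cyclic groups have trivial second homology. By Hopf's exact sequence
\[\pi_{2}(U)\longrightarrow H_{2}(U;\Z)\longrightarrow H_{2}(\Gamma;\Z),\]
the class $[E]$ is a multiple of the Hurewicz image of $\alpha$. Comparing degrees shows that the multiple is $d$, proving~(b).
\end{proof}

\begin{lemma}
  \label{serre}
  Let $U$ be as in Lemma~\ref{threefold}. There is a holomorphic bundle $\E$ of rank two on~$U$ with $\det\E\cong\omega_{U}^{-1}$ and a transverse section whose zero locus is $E$. If the image of $\rho$ is cyclic then
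  \[e(\E)=dw+\eta y,\]
  where $w\in\Omega(U,\E)$ lifts and $y\in\pi_{-1}(U^{\E-T})$.
\end{lemma}

\begin{proof}
We use the Hartshorne--Serre correspondence in the following form~\cite[Theorem 1.1]{Ar}. Let $C$ be a smooth subvariety of codimension two in a smooth variety $U$, with normal bundle~$\nu$. If $\mathcal{D}$ is a line bundle on $U$ with $\mathcal{D}|_{C}\cong\det\nu$ and $H^{2}(U,\mathcal{D}^{-1})=0$, then $C$ is the zero scheme of a section of a rank two bundle with determinant $\mathcal{D}$.

Take $C=E$ and $\mathcal{D}=\omega_{U}^{-1}$. The first condition holds by adjunction, as $\omega_{E}$ is trivial. By Serre duality $H^{2}(U,\omega_{U})$ is dual to $H^{1}(U,\mathcal{O}_{U})$, which vanishes as $\pi_{1}(U)$ is finite. This gives $\E$ and a section whose zero scheme is $E$. The section is transverse because $E$ is smooth of codimension two.

Now suppose that the image of $\rho$ is cyclic, and let $\alpha\colon S^{2}\to U$ satisfy $[E]=d\,\alpha_{\ast}[S^{2}]$. Since $c_{1}(\E-T)=0$, the virtual bundle $\alpha^{\ast}(\E-T)$ is stably trivial. So $\alpha$ can be made into a normal map, giving $w\in\Omega(U,\E)$ with homology class $\alpha_{\ast}[S^{2}]$. As $S^{2}$ is simply-connected, $w$ lifts. The element $e(\E)-dw$ is trivial in homology, so it is a multiple of $\eta$ by Lemma~\ref{eta}~(a).
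\end{proof}

Fix $n\geq 3$. Define $\rho_{1},\rho_{2}\colon\Z^{2}\to\Gamma$ by
\[\rho_{1}(x_{1},x_{2})=(x_{1},x_{2},0)\qquad\mbox{and}\qquad\rho_{2}(x_{1},x_{2})=(x_{1},0,0).\]
First apply Lemmas~\ref{threefold} and~\ref{serre} to $\rho_{1}$, with any degree, to obtain $U_{1}$ and $\E_{1}$. By Lemma~\ref{finiteindex} there is an integer $d\geq 3$ such that
\begin{equation}
  \label{choiced}
  d\cdot e(\E_{1})^{\wedge(n-1)}\in\Omega\big(U_{1}^{n-1},\E_{1}^{\boxplus(n-1)}\big)\quad\mbox{lifts.}
\end{equation}
Then apply the same lemmas to $\rho_{2}$ and this value of $d$ to obtain $U_{2}$ and $\E_{2}$. Let
\[\begin{array}{ll}
    Y=U_{1}^{n-1}\times U_{2}, & V=\E_{1}^{\boxplus(n-1)}\boxplus\E_{2}, \\[2mm]
    Y'=Y\times\CP^{1},\qquad & V'=V\boxplus H.
  \end{array}\]
The variety $Y$ has dimension $3n$ and fundamental group $\Gamma^{n}$, the bundle $V$ has rank $2n$, and~(\ref{torushyp}) holds with $A=E^{n}$.

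\begin{lemma}
  \label{absorb}
  The class $e(V')\in\Omega(Y',V')$ lifts.
\end{lemma}

\begin{proof}
Write $x=e(\E_{1})^{\wedge(n-1)}$. By Lemma~\ref{serre},
\[e(V')=x\wedge(dw+\eta y)\wedge e(H)=(dx)\wedge w\wedge e(H)+x\wedge y\wedge\eta\,e(H).\]
The second term is zero by Lemma~\ref{eta}~(b). In the first term $dx$ lifts by~(\ref{choiced}), $w$ lifts by Lemma~\ref{serre}, and $e(H)$ lifts because $\CP^{1}$ is simply-connected.
\end{proof}

Let $L$ be a very ample line bundle on $Y$, and write $L$ also for its pullback to $Y'$. Let $q$ be the index in $\Omega(Y',V')$ of the subgroup of elements that lift, which is finite by Lemma~\ref{finiteindex}. Choose $a\geq 1$ so large and so divisible that:
\begin{equation}
  \label{choicea}
  \begin{split}
    \bullet & \ \mbox{$V\otimes L^{a-1}$ is globally generated;} \\
    \bullet & \ \mbox{the conclusion of Proposition~\ref{twist} holds for $(Y,V,L)$ modulo $4$;} \\
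    \bullet & \ \mbox{the conclusion of Proposition~\ref{twist} holds for $(Y',V',L)$ modulo $q$.}
  \end{split}
\end{equation}

Let $X\subset Y$ be the zero locus of a general section $v$ of $V\otimes L^{a}$. By Bertini's Theorem $v$ is transverse, so $X$ is smooth of dimension $n$. By Lemma~\ref{lefschetz} the inclusion $X\to Y$ is $n$-connected. In particular, $X$ is connected and $\pi_{1}(X)\cong\Gamma^{n}$. By adjunction,
\begin{equation}
  \label{canonical}
  \omega_{X}\cong L^{2na}|_{X}.
\end{equation}
Let $v_{0}$ and $v_{1}$ be general sections of $L^{a}$ on $Y$, and let $Z\subset X$ be the smooth subvariety of codimension two on which both vanish. The blow-up of $X$ along $Z$ is the smooth hypersurface
\[\widehat{X}=\{(x,[t_{0}:t_{1}])\in X\times\CP^{1}\mid t_{0}v_{1}(x)=t_{1}v_{0}(x)\}.\]

\begin{lemma}
  \label{upper}
  The inclusion $\widehat{X}\to Y'$ is $n$-connected and $\cat\widehat{X}\leq n+1$.
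\end{lemma}

\begin{proof}
The line bundle $L^{a}\boxtimes H$ is ample on $X\times\CP^{1}$, so $\widehat{X}\to X\times\CP^{1}$ is $n$-connected by Lemma~\ref{lefschetz}. The map $X\times\CP^{1}\to Y'$ is also $n$-connected, and hence so is the composite.

As a submanifold of $Y'$, the blow-up $\widehat{X}$ is the zero locus of the transverse section $(v,t_{0}v_{1}-t_{1}v_{0})$ of $V'\otimes L^{a}$. So it represents $e(V'\otimes L^{a})$. By~(\ref{choicea}) there is a stable fibre homotopy equivalence $\theta$ with
\[\theta_{\ast}e(V'\otimes L^{a})=e(V')+qz\]
for some $z\in\Omega(Y',V')$. The first term lifts by Lemma~\ref{absorb} and the second lifts by the definition of $q$. Therefore $e(V'\otimes L^{a})$ lifts, and Proposition~\ref{smalltest} applied to $(Y',V'\otimes L^{a})$ gives $\cat\widehat{X}\leq n+1$.
\end{proof}

The lower bounds use the third coordinate of $\Gamma$. In each of the $n$ factors of $Y$ choose a loop representing $(0,0,1)\in\Gamma$, and let
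\[\gamma\colon(S^{1})^{n}\longrightarrow Y\]
be the product of these loops.

\begin{lemma}
  \label{lowerhat}
  We have $\cat\widehat{X}\geq n+1$.
\end{lemma}

\begin{proof}
As $m$ is even, the third coordinates of the $n$ factors of $\pi_{1}(Y')=\Gamma^{n}$ define $n$ classes in $H^{1}(Y';\Z/2\Z)$. Their product pulls back nontrivially along $(\gamma,\ast)\colon(S^{1})^{n}\to Y'$. This map factors up to homotopy through $\widehat{X}$, since $\widehat{X}\to Y'$ is $n$-connected. So the product is nonzero in $H^{n}(\widehat{X};\Z/2\Z)$. By Poincar\'e duality it has nonzero product with a further class of degree $n$. Hence the mod-$2$ cup length of $\widehat{X}$ is at least $n+1$.
\end{proof}

\begin{lemma}
  \label{lower}
  For every $s\geq 1$ we have $\TC_{s}(X)\geq(s+1)n-1$.
\end{lemma}

\begin{proof}
The class $e(V\otimes L^{a})$ is supported on $X$. So by~(\ref{choicea}), some element of $e(V)+4\,\Omega(Y,V)$ is supported on $X$. This is the first hypothesis of Proposition~\ref{largetest}. It remains to find the classes $u_{i}$.

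Identify $\pi_{1}(\Lambda)$ with $\Z/m\Z$ using the loop in Lemma~\ref{lens}. The space $\Lambda$ is the $7$-skeleton of $K(\Z/m\Z,1)$, and each factor of $Y$ has real dimension $6$. So for $1\leq i\leq n$ and $1\leq j\leq 3$ there is a map from the $i^{th}$ factor of $Y$ to $\Lambda$ that induces the $j^{th}$ coordinate $\Gamma\to\Z/m\Z$. Let $\lambda_{ij}\in R^{1}(Y)$ be the pullback of $\lambda$. Let $I$ be the set of the $2n-1$ pairs $(i,j)$ with $j\leq 2$ and $(i,j)\neq(n,2)$.

A map from $E$ or $S^{1}$ to $\Lambda$ is determined up to homotopy by its effect on $\pi_{1}$. So the definitions of $\rho_{1}$, $\rho_{2}$ and $\gamma$ give
\begin{equation}
  \label{restrictions}
  \begin{array}{lll}
    \lambda_{ij}|_{A}=p_{ij}^{\ast}\sigma,\qquad & \gamma^{\ast}\lambda_{ij}=0\qquad & \mbox{for $(i,j)\in I$,} \\[2mm]
    \lambda_{i3}|_{A}=0, & \gamma^{\ast}\lambda_{i3}=p_{i}^{\ast}\sigma & \mbox{for $1\leq i\leq n$.}
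  \end{array}
\end{equation}
Here $p_{ij}$ projects $A=E^{n}$ onto the $j^{th}$ circle of its $i^{th}$ factor, and $p_{i}$ projects $(S^{1})^{n}$ onto its $i^{th}$ factor.

Suppose that $s=1$. Take $K$ to be a point. By Proposition~\ref{largetest} the product of the $2n-1$ classes $\lambda_{ij}$ with $(i,j)\in I$ is nonzero on $X$. These classes vanish on a point, so $\cat X\geq 2n-1$ by Lemma~\ref{cuplength}.

Suppose that $s\geq 2$, and let $\pr_{l}\colon Y^{s}\to Y$ be the projections. Consider the classes
\begin{equation}
  \label{zerodivisors}
  \begin{array}{ll}
    \pr_{1}^{\ast}\lambda_{ij}-\pr_{2}^{\ast}\lambda_{ij}\qquad & \mbox{for $(i,j)\in I$,} \\[2mm]
    \pr_{l}^{\ast}\lambda_{i3}-\pr_{1}^{\ast}\lambda_{i3} & \mbox{for $1\leq i\leq n$ and $2\leq l\leq s$.}
  \end{array}
\end{equation}
There are $r=(s+1)n-1$ of them, and each vanishes on the diagonal. As $X\to Y$ is $n$-connected, we may alter $\gamma$ by a homotopy so that its image lies in $X$. Let $K=((S^{1})^{n})^{s-1}$, and let $u_{1},\ldots,u_{r}$ be the pullbacks of the classes~(\ref{zerodivisors}) along
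\[1\times\gamma^{s-1}\colon Y\times K\longrightarrow Y^{s}.\]
By~(\ref{restrictions}), their restrictions to $A\times K$ are the pullbacks of $\sigma$ along all the coordinate projections except $p_{n2}$. By Proposition~\ref{largetest}, $u_{1}\cdots u_{r}$ is nonzero on $X\times K$. Since $1\times\gamma^{s-1}$ maps $X\times K$ into $X^{s}$, the product of the classes~(\ref{zerodivisors}) is nonzero on $X^{s}$. Lemma~\ref{cuplength} now gives $\TC_{s}(X)\geq r$.
\end{proof}

Lemmas~\ref{upper} and~\ref{lower}, together with~(\ref{TCupper}), give the following.

\begin{thm}
  \label{general}
  Let $n\geq 3$. The smooth projective $n$-fold $X$ constructed above and its blow-up $\widehat{X}$ along $Z$ satisfy
  \[\TC_{s}(\widehat{X})\leq s(n+1)\qquad\mbox{and}\qquad\TC_{s}(X)\geq(s+1)n-1\]
  for every $s\geq 1$.\hfill$\Box$
\end{thm}

The case $s=1$ leads to the theorem in the Introduction.

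\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{general} and Lemma~\ref{lowerhat}, $\cat\widehat{X}=n+1$ and $\cat X\geq 2n-1$. The map $\widehat{X}\to X$ has degree one and $n+1<2n$, so Lemma~\ref{maximal} gives $\cat X<2n$. Hence $\cat X=2n-1$. We have seen that $\pi_{1}(X)\cong\Gamma^{n}$. By~(\ref{canonical}), $\omega_{X}$ is ample and has a square root, so $X$ is Spin.
\end{proof}

\section{Applications}
\label{sec:apps}

We draw three consequences of Theorems~\ref{main} and~\ref{general}.
\medskip

The first concerns Rudyak's inequality for birational morphisms. Let $\delta(n)$ be the largest value of $\cat X-\cat X'$, taken over all birational morphisms $X'\to X$ of smooth complex projective varieties of dimension $n$.

\begin{prop}
  \label{birational}
  We have $\delta(1)=\delta(2)=0$, and $n-2\leq\delta(n)\leq n-1$ for $n\geq 3$. In particular, $\cat X'\geq\cat X$ for every birational morphism $X'\to X$ of smooth projective $n$-folds if and only if $n\leq 2$.
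\end{prop}

\begin{proof}
A birational morphism has degree one. For $n\leq 2$ the statement therefore follows from Rudyak's theorem that a degree one map of closed oriented manifolds of real dimension at most four does not raise category~\cite{Ru17}. For $n\geq 3$, Theorem~\ref{main} gives $\delta(n)\geq n-2$. By~(\ref{range}), the value $\delta(n)=n$ would require $\cat X'=n$ and $\cat X=2n$, which Lemma~\ref{maximal} excludes.
\end{proof}

We do not know which of the two values $\delta(n)$ takes when $n\geq 3$. Notice also that the real dimension of the variety in Theorem~\ref{main} satisfies $2n\leq 2\cat X-3$. So the hypothesis that the map be normal cannot be removed from the theorem of Dranishnikov and Scott~\cite{DSc}, even for projective threefolds.
\medskip

The second consequence is that the inequality for topological complexity studied in~\cite{RS,Sc} fails in general, and already fails for birational morphisms.

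\begin{prop}
  \label{complexity}
  Let $s\geq 2$ and $n\geq s+2$. There is a birational morphism $\widehat{X}\to X$ of smooth projective $n$-folds with
  \[\TC_{s}(X)-\TC_{s}(\widehat{X})\geq n-s-1>0.\]
  In particular, for each $s$ a degree one map of closed oriented manifolds can raise $\TC_{s}$ by an arbitrarily large amount.
\end{prop}

\begin{proof}
By Theorem~\ref{general} the difference is at least $(s+1)n-1-s(n+1)=n-s-1$.
\end{proof}

For example, there is a projective fourfold $X$ with $\TC(X)\geq 11$ whose blow-up along a smooth surface has topological complexity at most $10$.
\medskip

The third consequence concerns generalized cohomology. The category of a simply-connected projective variety equals its rational cup length. For the varieties in Theorem~\ref{main}, the category is not detected by cup length in any complex oriented theory. This includes ordinary cohomology with coefficients in a commutative ring, complex $K$-theory and complex cobordism.

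\begin{prop}
  \label{oriented}
  Let $X$ be as in Theorem~\ref{main} and let $h^{\ast}$ be a complex oriented multiplicative cohomology theory. Then every product of $n+2$ elements of $\widetilde{h}^{\ast}(X)$ is zero, although $\cat X=2n-1$.
\end{prop}

\begin{proof}
The blow-down $\beta\colon\widehat{X}\to X$ is a holomorphic map of compact complex manifolds, so it has a Gysin homomorphism satisfying $\beta_{!}\beta^{\ast}u=u\cdot\beta_{!}(1)$. As $\beta$ is an isomorphism over $X-Z$, the class $\beta_{!}(1)$ restricts to $1$ at a point of $X-Z$. So it differs from $1$ by a nilpotent element and is a unit. Hence $\beta^{\ast}$ is injective. Products of $n+2$ reduced classes vanish on $\widehat{X}$ because $\cat\widehat{X}=n+1$, and therefore they vanish on $X$.
\end{proof}

\end{document}
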